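\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\HF}{\widehat{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\KL}{\mathrm{D}_{KL}}
\newcommand{\dist}{\operatorname{dist}}
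\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Private Convex Optimization with Nearly Linear Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study private minimization of the non-smooth convex Lipschitz losses of $n$ users on $\R^d$. We give an $(\eps,\delta)$-DP algorithm whose output has both the optimal empirical risk and the optimal population loss, up to absolute constants, and which makes $O(n\log^5 n)$ subgradient queries in every dimension. At $d=n$ the best previous bound was $\tO(n^{4/3})$. The algorithm can also be run with $O(nd\log^5n)$ queries to function values. For the empirical risk, this improves the $\tO(\eps^2n^2)$ bound of Gopi, Lee and Liu whenever $d\ll\eps^2n$. The resulting query complexities match known lower bounds up to logarithmic factors in both models.

The proofs rest on two tools that may be useful elsewhere:
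\begin{itemize}
\item A momentum method with $O(\log n)$ noisy momenta, one for each time scale. Its trajectory satisfies Gaussian differential privacy although it reads one user at a time, and a free energy argument shows that it converges without smoothness.
\item A generalization theorem for convex Lipschitz losses. The excess population loss of \emph{any} private algorithm is at most $e^\eps$ times its excess empirical risk, plus the non-private rate and a term of order $\delta$.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

Differential privacy (DP) \cite{DMNS06,DKM06} limits what the output of a computation reveals about any one participant.

\begin{definition}[$(\eps,\delta)$-DP]
Two datasets are neighbors if they differ in the data of one user. A randomized algorithm $\cA$ is $(\eps,\delta)$-DP if $\Pr[\cA(\cD)\in O]\le e^\eps\Pr[\cA(\cD')\in O]+\delta$ for all neighbors $\cD,\cD'$ and all measurable sets $O$.
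\end{definition}

Throughout, $\cK\subset\R^d$ is a compact convex set of diameter $D$, each loss $f(\cdot;s)$ is convex and $G$-Lipschitz on $\cK$, and the dataset is $\cD=(s_1,\dots,s_n)$ with $n\ge2$. We assume no smoothness.

\paragraph{DP Empirical Risk Minimization (DP-ERM)}
The first problem is to find privately a point $x\in\cK$ with small \emph{excess empirical risk} $\E F(x;\cD)-\min_\cK F(\cdot;\cD)$, where $F(x;\cD)=\frac1n\sum_if(x;s_i)$. The optimal rate is $GD\alpha^*$ \cite{BST14}, where
\[
\alpha^*=\frac{\sqrt{d\log(1/\delta)}}{\eps n}.
\]

\paragraph{DP Stochastic Convex Optimization (DP-SCO)}
In the second problem the users are independent samples from a distribution $\cP$. The goal is a small \emph{excess population loss} $\E\HF(x)-\min_\cK\HF$, where $\HF(x)=\E_{s\sim\cP}f(x;s)$. The optimal rate is $GD(\alpha^*+n^{-1/2})$ \cite{BFTT19}.

\paragraph{Value queries}
Gopi, Lee and Liu \cite{GLL22} obtained both rates from a regularized exponential mechanism, which they implemented with queries to the values $f(x;s_i)$. For DP-SCO they use $\tO(\min\{\eps^2n^2/\log(1/\delta),nd\})$ queries and prove a matching lower bound. For DP-ERM they need a weaker regularizer, and the number of queries is $\tO(\eps^2n^2/\log(1/\delta))$ however small $d$ is. Solving the subproblems of a localization scheme by cutting planes costs $\tO(nd^2)$ value queries instead.

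\begin{question}
Can one output attain both optimal rates with $\tO(nd)$ value queries?
\end{question}

\paragraph{Gradient queries}
For smooth losses, $O(n)$ gradient queries suffice for DP-SCO \cite{FKT20}. Whether this extends to non-smooth losses has been asked repeatedly \cite{BFGT20,KLL21,CJJ23,CGT25}. Table~\ref{tab:prior} lists the best bounds known to us. Carmon et al.\ \cite{CJJ23} reach nearly linear complexity for DP-SCO when $d\lesssim\sqrt n$, with extra logarithmic factors in the loss. Menart and Nikolov \cite{MN26} prove a super-linear lower bound in high dimension for a class of methods that includes noisy SGD.

\begin{question}
Do $\tO(n)$ subgradient queries suffice for non-smooth losses in every dimension?
\end{question}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|c|c|}
\hline
 & Oracle & DP-ERM & DP-SCO\\
\hline\hline
Cutting planes & subgradient & $nd$ & $nd$\\
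\cite{AFKT21}, see \cite{MN26} & subgradient & $n^2/\sqrt d$ & $\min\{n^{3/2},n^2/\sqrt d\}$\\
\cite{KLL21} & subgradient & $n^{3/2}/d^{1/8}+n^2/d$ & $\min\{n^{5/4}d^{1/8},n^{3/2}/d^{1/8}\}$\\
\cite{CJJ23} & subgradient & -- & $\min\{n,n^2/d\}+\min\{(nd)^{2/3},n^{4/3}\}$\\
This paper & subgradient & $n$ & $n$\\
\hline
\cite{GLL22} & value & $n^2$ & $\min\{n^2,nd\}$\\
This paper & value & $nd$ & $nd$\\
\hline
\end{tabular}
\caption{Queries used to reach the optimal rate when $\eps=\Theta(1)$ and $d\le n^2$. Logarithmic factors are omitted.}
\label{tab:prior}
\end{table}

\subsection{Our Contributions}

We answer both questions affirmatively with one algorithm.

\begin{theorem}[DP-ERM and DP-SCO]\label{thm:main}
Let $0<\eps\le1$ and $0<\delta\le\frac1{10}$. There is an $(\eps,\delta)$-DP algorithm that makes $O(n\log^5n)$ subgradient queries, all at points of $\cK$, and has excess empirical risk
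\[
O\Big(\frac{GD\sqrt{d\log(1/\delta)}}{\eps n}\Big)
\]
on every dataset. If the users are drawn i.i.d.\ from $\cP$ and $\delta\le n^{-1/2}$, the same output has excess population loss
\[
O\Big(\frac{GD}{\sqrt n}+\frac{GD\sqrt{d\log(1/\delta)}}{\eps n}\Big).
\]
The same guarantees can be achieved with $O(nd\log^5n)$ value queries at points of $\cK$ and no subgradient queries.
\end{theorem}

The constants are absolute, and the two error bounds have no extra logarithmic factors. The bound on the population loss follows from the bound on the empirical risk, by the next theorem.

\begin{theorem}[Generalization]\label{thm:gen}
Let $\cA$ be any $(\eps,\delta)$-DP algorithm with outputs in $\cK$ whose excess empirical risk is at most $GD\alpha$ on every dataset. Then its excess population loss is at most
\[
GD\big(e^\eps(\alpha+n^{-1/2})+3\delta\big).
\]
\end{theorem}

In particular, when $\delta\le n^{-1/2}$ the mechanism of \cite{GLL22} with its DP-ERM parameters is already optimal for DP-SCO. The closest earlier reduction, in \cite{MN26}, calls a DP-ERM algorithm polylogarithmically many times and loses polylogarithmic factors.

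In Section~\ref{sec:opt} we extend Theorem~\ref{thm:main} to every target error and compare it with the lower bounds of \cite{GLL22,MN26}. The super-linear bound of \cite{MN26} concerns methods that see each non-adaptive batch of gradients only through one private message. Our algorithm stores each gradient in hidden momenta and uses it at every later step, so it lies outside that model.

We work with exact real arithmetic. Our constants are far larger than the constant $2$ in \cite{GLL22}, and we make no attempt to optimize them. Theorem~\ref{thm:main} counts queries, and its algorithm takes polynomially many further steps that involve no query. If the losses are Lipschitz on all of $\R^d$ and may be queried there, these steps can be skipped, and the subgradient algorithm needs only $\tO(nd)$ arithmetic operations (Theorem~\ref{thm:time}).

\section{Techniques}

This section is an informal overview, with $G=D=1$ and target error $\alpha$. We take from \cite{GLL22} the view that a private optimizer should behave like a Gibbs distribution at temperature about $\alpha/d$. Unlike them, we do not produce a sample from that distribution. We run a dynamics that nearly preserves it, and use this only to bound the energy.

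\subsection{Privacy from Momenta at All Scales}

Our iterate $x$ moves with velocity $v=\sum_j\theta_ju_j$, a weighted sum of $O(\log n)$ momenta. Every momentum receives the same stochastic gradient, scaled by its weight. For $j=1,2,\dots$, the momentum $u_j$ forgets its past at rate $2^{-j}$ and receives Gaussian noise. One last momentum is undamped.

A single gradient changes all the momenta at once. At first the change in $v$ is hidden by the noise of the fastest momentum. After two steps it is hidden by the noise of the next one, and so on. More precisely, the trajectory is a function of noisy exponential moving averages of the gradients at all dyadic scales (Lemma~\ref{lem:privacy}).

This is a form of correlated noise, in the tradition of the tree mechanism \cite{DNPR10,CSS11} and its use in optimization \cite{KMS21,DMR22}. Exponentially decaying buffers are used to generate such noise in \cite{DMP24}. Correlated noise is combined with acceleration for \emph{smooth} losses in \cite{CGT25}. Summing momenta with different damping is the non-private method of \cite{LSZG19}.

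\subsection{Convergence from the Free Energy}

The difficulty with non-smooth losses is that rapid noise changes the gradients completely, so its effects need not cancel. We give each damped momentum exactly the noise that makes $\cN(0,\tau I)$ stationary, for one common temperature $\tau$. This is the fluctuation--dissipation relation used by colored-noise thermostats in molecular dynamics \cite{CBP09}. With this choice, the noise and the damping together cannot increase the free energy
\[
\E[\text{energy}]-\tau\cdot\text{entropy}.
\]
The entropy can grow by only $O(d\log n)$. So the damped momenta raise the energy by only $O(\tau d\log n)$ in total, however much noise they inject. Convexity alone controls the discretization error. For overdamped Langevin dynamics, a free energy analysis of a discretization appears in \cite{DMM19}.

A virial identity then bounds the average suboptimality by a constant times the average kinetic energy. Together with the energy bound, this shows that a random point of the trajectory improves on the starting point by a constant factor. Averaging along Hamiltonian trajectories is used for smooth optimization in \cite{WSF26}; see also \cite{FW25}. Our damped momenta are colder than $\alpha/d$ by a logarithmic factor, which keeps logarithms out of the error. We pay for this with polylogarithmically many passes over the data.

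\subsection{Stochastic Gradients that Do Not Add Heat}

With $N$ ordinary stochastic gradients, the argument above has an error term of order $N^{-1/2}$. For $N\approx n$ this is too large for DP-ERM when $d\ll n$. To remove it, we query a gradient only with a small probability at each step, and we multiply it by a factor close to $1$ that depends on the velocity. The factor is chosen so that the random update changes the free energy almost exactly as the full gradient would (Lemma~\ref{lem:lazy}). The bias from this factor is controlled by an anchor point, as in SVRG \cite{JZ13}. Subsampled updates that preserve a Gibbs measure are familiar from piecewise deterministic samplers \cite{BVD18,BFR19}. Ours must also have uniformly bounded size, for the sake of privacy.

\subsection{Generalization from Privacy}

Carmon, Livni and Yehudayoff \cite{CLY23} split each loss into a linear part and a nonnegative Bregman divergence at the population minimizer. The linear part converges uniformly at rate $n^{-1/2}$. For a nonnegative statistic, privacy gives a \emph{multiplicative} comparison between its empirical and population means \cite{DFH15}. Theorem~\ref{thm:gen} combines these two observations.

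\section{Preliminaries}

All norms are Euclidean, and $B(0,r)$ is the ball of radius $r$ about the origin.

\subsection{Differential Privacy}

The privacy curve of two laws is $\delta(P\|Q)(\eps)=\sup_O\{Q(O)-e^\eps P(O)\}$. An algorithm is \emph{$\mu$-GDP} \cite{DRS22} if, for all neighbors, the curve of its two output laws is at most $\delta(\cN(0,1)\|\cN(\mu,1))$. This property is preserved by post-processing, and by averaging over randomness that is independent of the data.

By \cite[Lemma 6.3]{GLL22}, $\mu$-GDP implies $(\eps,\delta)$-DP if $\mu\le\sqrt{2\log(1/2\delta)+2\eps}-\sqrt{2\log(1/2\delta)}$. For $\eps\le1$ and $\delta\le\frac1{10}$, this condition holds with
\begin{equation}\label{eq:mu}
\mu=\frac{\eps}{2\sqrt{\log(1/\delta)}}\le1 .
\end{equation}

The next lemma is known \cite{ST22}. We include its short proof.

\begin{lemma}[Adaptive Gaussian composition]\label{lem:adaptive}
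Let $Y_1,Y_2,\dots$ be a finite sequence of random vectors. Suppose that, given the past, $Y_t$ has law $\cN(m_t,I)$ under $P$ and law $\cN(m_t',I)$ under $Q$, where $m_t,m_t'$ are functions of the past. If $\sum_t\|m_t-m_t'\|^2\le\mu^2$ along every sequence, then $\delta(P\|Q)\le\delta(\cN(0,1)\|\cN(\mu,1))$.
\end{lemma}

\begin{proof}
Append one scalar observation to make the sum exactly $\mu^2$. This can only increase the curve. Now $\log\frac{dQ}{dP}=M-\mu^2/2$, where $M=\sum_t\ip{m_t'-m_t}{Y_t-m_t}$. Conditioning step by step gives $\E_P\exp(\lambda M-\lambda^2\mu^2/2)=1$ for all real $\lambda$, so $M\sim\cN(0,\mu^2)$ under $P$. The curve equals $\E_P(\frac{dQ}{dP}-e^\eps)_+$, so it is the Gaussian curve.
\end{proof}

\subsection{Optimization}

A subgradient query $(x,i)$ returns $g(x;s_i)\in\partial f(x;s_i)$, where $g$ is a fixed measurable selection. A value query returns $f(x;s_i)$. A convex $G$-Lipschitz function $f$ on $\cK$ has the convex $G$-Lipschitz extension $x\mapsto\inf_{z\in\cK}\{f(z)+G\|x-z\|\}$ to $\R^d$. The two functions have the same subgradients in the interior of $\cK$.

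We also use the following first-order condition \cite{Ber73}, stated in this form in \cite{CLY23}. If $x^*$ minimizes $\E_sf(\cdot;s)$ over $\cK$, then there are subgradients $g_s$ of the extended losses at $x^*$, measurable in $s$, such that
\begin{equation}\label{eq:firstorder}
\|g_s\|\le G,\qquad \ip{\E_sg_s}{x-x^*}\ge0\quad\text{for all }x\in\cK .
\end{equation}

\subsection{Entropy and Divergence}

We write $S(Z)$ for differential entropy and $\KL$ for Kullback--Leibler divergence. We use the following standard facts. The divergence is convex, obeys the chain rule, is invariant under bijections, and does not increase when a Markov kernel is applied to both arguments. The entropy is invariant under volume-preserving bijections and does not decrease when independent noise is added. Finally, $S(Z)\le-\E\log p(Z)$ for every probability density $p$.

\section{The Multiscale Momentum Method}\label{sec:method}

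We first treat an unconstrained problem. Section~\ref{sec:dp} reduces DP-ERM to it.

\begin{problem}\label{prob:core}
User $i$ holds a convex $1$-Lipschitz function $f_i:\R^d\to\R$ and a measurable selection $g_i(x)\in\partial f_i(x)$. Write $F=\frac1n\sum_if_i$ and $g=\frac1n\sum_ig_i$. A public function $\omega:\R^d\to[0,\infty)$ is convex and $n^9$-Lipschitz, with a measurable subgradient selection $\nabla\omega$ that vanishes wherever $\omega$ does. The function $V=F+\omega$ has a minimizer $x^*\in B(0,1)$. We are given a point $y_0\in B(0,1)$, independent of the data, with $\omega(y_0)=0$, and a number $\mu\le1$ with $\mu n\ge10^4\sqrt d$. The goal is to minimize $V$ under $\mu$-GDP.
\end{problem}

In particular $n\ge10^4$ and $d\le10^{-8}n^2$. Fix
\[
J=\lceil20\log_2n\rceil,\qquad T=J^32^J,\qquad q=nJ2^{-J},\qquad\gamma=1/J .
\]
Then $266\le J\le n$, $2^J\ge n^{20}$, $qT=nJ^4$ and $2^{-J}\le q\le\frac12$.

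\subsection{A Lazy Shift}

Shifting a random variable $W$ by $-qc$ changes $\KL(W\|\cN(0,1))$ by $-qc\,\E W+q^2c^2/2$. Suppose instead that we shift it by $-c$ with probability $q$. The change can then exceed $-qc\,\E W$ by a term of order $qc^2$, which is too much for us. The following slightly modified shift has an error of order $q^2$.

Let $\varphi$ be the standard normal density. Define $\chi$ by $\chi(0)=0$ and $\chi'(w)=\min\{1,(J-|w|)_+\}$. Thus $\chi$ is odd, $|\chi|\le J$, and $\chi'$ is $1$-Lipschitz with values in $[0,1]$. For $0<c\le J^{-3}$, consider the positive probability densities
\[
\nu(w)=Z^{-1}e^{c(w-\chi(w))}\varphi(w),\qquad\widetilde\nu(w)=(1-c\chi(w))\varphi(w),
\]
where $Z$ is a normalizing constant. Let $\Psi_c$ be the increasing bijection of $\R$ that pushes $\nu$ forward to $\widetilde\nu$. It is jointly continuous in $(c,w)$. Set
\[
\rho(c,w)=\frac{w-\Psi_c(w)}{c}.
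\]

\begin{lemma}\label{lem:lazy}
Let $0<c\le J^{-3}$.
\begin{enumerate}
\item[(a)] For all $w$ we have $|\rho(c,w)-1|\le3J^{-2}$, and hence $1\le(1+\gamma)\rho(c,w)\le1+2\gamma$.
\item[(b)] Let $W$ satisfy $\KL(W\|\varphi)<\infty$. Let $I$ be an independent Bernoulli$(q)$ variable. Put $W'=\Psi_c(W)$ if $I=1$, and $W'=W$ otherwise. Then
\[
\KL(W'\|\varphi)\le\KL(W\|\varphi)-qc\,\E W+2q^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $0\le b\le2c$,
\[
\frac{d}{dw}\log\frac{\nu(w)}{\widetilde\nu(w-b)}=c-b+c\Big[\frac{\chi'(w-b)}{1-c\chi(w-b)}-\chi'(w)\Big].
\]
The bracket has absolute value at most $2c+2cJ\le3J^{-2}$. For $b=c(1-3J^{-2})$ the likelihood ratio is therefore nondecreasing, so $\nu$ stochastically dominates $\widetilde\nu$ shifted by $b$. Comparing quantiles gives $w\ge\Psi_c(w)+b$. For $b=c(1+3J^{-2})$ the ratio is nonincreasing, and the inequality is reversed.

(b) We have $w-\chi(w)\le(w-J+1)_+$. Hence
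\[
Z\le1+\int_0^\infty e^{ct}\varphi(J-1+t)\,dt\le1+e^{-(J-1)^2/2}\le1+q .
\]
Define a law $Q$ on $\R\times\{0,1\}$ by the densities $Q(w,1)=q\widetilde\nu(w)$ and $Q(w,0)=(1-q+qc\chi(w))\varphi(w)$. Its first marginal is $\varphi$. By data processing,
\begin{align*}
\KL(W'\|\varphi)&\le\KL\big((W',I)\,\|\,Q\big)\\
&=q\,\KL(\Psi_c(W)\|\widetilde\nu)+(1-q)\KL(W\|\varphi)-(1-q)\,\E\log\Big(1+\frac{qc\chi(W)}{1-q}\Big).
\end{align*}
Since $\Psi_c$ is a bijection,
\[
\KL(\Psi_c(W)\|\widetilde\nu)=\KL(W\|\nu)=\KL(W\|\varphi)-c\,\E[W-\chi(W)]+\log Z .
\]
Since $-\log(1+x)\le-x+x^2$ for $|x|\le\frac12$, the logarithmic term in the previous display contributes at most $-qc\,\E\chi(W)+2q^2c^2J^2$. The two terms containing $\E\chi(W)$ cancel. What remains is $q\log Z+2q^2c^2J^2\le2q^2$.
\end{proof}

\subsection{The Algorithm}

The method runs in phases. A phase has an anchor $y$ and an error level $\alpha\in[10^4\sqrt d/n,1]$. Its step size and temperature are
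\[
h=\frac{100}{T\sqrt\alpha},\qquad\tau=\frac{\alpha}{dJ}.
\]
Its state is $z=(x,\bu)$, where $\bu=(u_1,\dots,u_{J+1})$ and each $u_j\in\R^d$. The momenta have parameters
\begin{align*}
a_j&=1-2^{-j},&\theta_j&=J^{-1/2},&\sigma_j^2&=\tau(1-a_j^2)\qquad(1\le j\le J),\\
a_{J+1}&=1,&\theta_{J+1}&=1,&\sigma_{J+1}^2&=\alpha/(dT).
\end{align*}
The velocity is $v=\sum_j\theta_ju_j$. Note that $\sum_j\theta_j^2=2$.

For $v,\Delta\in\R^d$ with $0<\|\Delta\|\le2(1+\gamma)$, define
\begin{equation}\label{eq:kick}
R(v,\Delta)=\rho(c,w)\,\frac{\Delta}{q},\qquad\text{where}\quad c=\frac{h\|\Delta\|}{q}\sqrt{\frac2\tau},\quad w=\frac{\ip{v}{\Delta}}{\|\Delta\|\sqrt{2\tau}} .
\end{equation}
Set $R(v,0)=0$. Since $h/q=100/(\sqrt\alpha\,nJ^4)$, we have $c\le300\frac{\sqrt d}{\alpha n}J^{-7/2}\le J^{-3}$. So Lemma~\ref{lem:lazy} applies, and $R$ is continuous.

\begin{algorithm}[ht]
\caption{$\mathrm{Phase}(y,\alpha)$}\label{alg:phase}
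Query and store $g_1(y),\dots,g_n(y)$\;
Draw independently $x_0\sim\cN(y,4^{-J}I)$ and $u_{j,0}\sim\cN(0,\tau I)$ for $j\le J+1$\;
\For{$t=1,\dots,T$}{
$x_t\leftarrow x_{t-1}+hv_{t-1}$, where $v_{t-1}=\sum_j\theta_ju_{j,t-1}$\;
$m_t\leftarrow g(y)+\nabla\omega(x_t)+\alpha x_t$\;
Draw $I_t\sim\mathrm{Bernoulli}(q)$, and draw $i_t$ uniformly from $[n]$\;
\leIf{$I_t=1$}{$r_t\leftarrow R\big(v_{t-1},(1+\gamma)(g_{i_t}(x_t)-g_{i_t}(y))\big)$}{$r_t\leftarrow0$}
$b_t\leftarrow m_t+r_t$\;
$u_{j,t}\leftarrow a_j(u_{j,t-1}-h\theta_jb_t)+\sigma_j\xi_{j,t}$ for $j\le J+1$, with independent $\xi_{j,t}\sim\cN(0,I)$\;
}
\Return $x_{t^*}$, where $t^*$ is uniform in $[T]$\;
\end{algorithm}

By Lemma~\ref{lem:lazy}(a), at a step with $I_t=1$ we have
\begin{equation}\label{eq:rt}
r_t=\frac{\lambda}{q}\big(g_{i_t}(x_t)-g_{i_t}(y)\big)\ \text{ for some }\lambda\in[1,1+2\gamma],\qquad\text{so}\quad\|r_t\|\le\frac{5}{2q}.
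\end{equation}

The full method sets $\alpha_k=0.9^k$. It computes $y_{k+1}=\mathrm{Phase}(y_k,\alpha_k)$ for $k=0,1,\dots$ as long as $\alpha_k\ge10^4\sqrt d/(\mu n)$, and returns the last point $y_{\mathrm{out}}$. There are at most $J$ phases.

The \emph{schedule} is the list of all the variables $I_t,i_t,t^*$ of all phases. It is independent of the data and can be drawn in advance. Divide each phase into $J^3$ consecutive blocks of $2^J$ steps. Call the schedule \emph{good} if, for each user $i$, each block has at most $2J$ steps with $I_t=1$ and $i_t=i$.

\begin{theorem}\label{thm:core}
For Problem~\ref{prob:core}, the method has the following properties.
\begin{enumerate}
\item[(i)] The schedule is good with probability at least $1-n^{-4}$. With a good schedule, the method makes at most $3nJ^5$ queries.
\item[(ii)] For every fixed good schedule, the list of all anchors and all positions $x_t$ is $\mu$-GDP. This holds for arbitrary measurable maps $g_i$ with $\|g_i\|\le1$, provided $g_i$ depends only on user $i$.
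\item[(iii)] We have $\E V(y_{\mathrm{out}})-V(x^*)\le6\cdot10^5\sqrt d/(\mu n)$. Moreover, each anchor $y_k$ and each position $x_t$ has expected suboptimality at most $66$. These expectations are over all schedules.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (i)]
The count for one user and one block is binomial with mean $J$. It exceeds $2J$ with probability at most $e^{-J/3}\le n^{-9}$. There are at most $nJ^4\le n^5$ such counts. With a good schedule, each phase makes at most $n+2nJ^4$ queries.
\end{proof}

We prove (ii) and (iii) in the next two sections.

\section{GDP of the Multiscale Momentum Method}

Fix a good schedule and consider one phase. Put $a_0=0$, with the convention $0^0=1$. For $1\le l\le J+1$, define
\[
\beta_l=\sum_{j\ge l}\theta_j^2,\qquad\lambda_l=\frac{h\beta_l(a_l-a_{l-1})}{\theta_l\sigma_l},\qquad Y_{l,t}=\xi_{l,t}-\lambda_l\sum_{k=1}^ta_{l-1}^{t-k}b_k .
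\]
Up to scaling, $Y_{l,t}$ is a noisy moving average of the forces $b_k$. Write $Y_t=(Y_{l,t})_l$.

\begin{lemma}\label{lem:privacy}
The velocity $v_t$ and the position $x_{t+1}$ are functions of $z_0,Y_1,\dots,Y_t$ that do not depend on the data. Given $y$, $z_0$ and $Y_1,\dots,Y_{t-1}$, the vector $Y_t$ is Gaussian with identity covariance. For neighboring datasets, along every sequence $(Y_t)$, the squared distances between the two conditional means sum to at most
\[
\Big(\frac{3600\sqrt d}{\alpha n}\Big)^2 .
\]
\end{lemma}

\begin{proof}
Unrolling the update of the momenta gives
\[
v_t=\sum_j\theta_ja_j^tu_{j,0}+\sum_{k=1}^t\sum_l\theta_l\sigma_la_l^{t-k}\xi_{l,k}-h\sum_{k=1}^t\Big(\sum_j\theta_j^2a_j^{t-k+1}\Big)b_k .
\]
For $N\ge1$, summation by parts and the factorization of $a_l^N-a_{l-1}^N$ give
\[
\sum_j\theta_j^2a_j^N=\sum_l\beta_l(a_l^N-a_{l-1}^N)=\sum_l\beta_l(a_l-a_{l-1})\sum_{e=0}^{N-1}a_l^{N-1-e}a_{l-1}^e .
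\]
Substituting this with $N=t-k+1$ and exchanging the sums, we obtain
\[
v_t=\sum_j\theta_ja_j^tu_{j,0}+\sum_{k=1}^t\sum_l\theta_l\sigma_la_l^{t-k}Y_{l,k}.
\]
This proves the first claim. The force $b_t$ is a function of the data and of $y,x_t,v_{t-1}$. So $b_1,\dots,b_t$ are determined by the data and by $y,z_0,Y_1,\dots,Y_{t-1}$. Since the $\xi_{l,t}$ are fresh, the second claim follows.

Now let two datasets differ in user $i$, and fix $y$, $z_0$ and the sequence $(Y_t)$. The positions and velocities are then the same for both datasets. The vectors $m_t$ differ by at most $2/n$. The vectors $r_t$ are equal unless user $i$ is queried at step $t$. By \eqref{eq:rt}, the forces differ in norm by at most
\[
e_t=\frac2n+\frac5q\,\mathbf 1\{I_t=1,\ i_t=i\}.
\]
The sum of $e_t$ over any block is at most $M:=2\cdot2^J/n+10J/q=12\cdot2^J/n$.

For $0\le l\le J$, let $\bar e_{l,t}=\sum_{k\le t}a_l^{t-k}e_k$. Since $\sum_{k\ge0}a_l^k=2^l$, we have $\sum_t\bar e_{l,t}\le2^lJ^3M$. Since $a_l^{2^J}\le e^{-1}$, summing over the current and the earlier blocks gives $\bar e_{l,t}\le M+M/(1-e^{-1})\le3M$. Therefore
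\[
\sum_t\bar e_{l,t}^{\,2}\le3\cdot2^lJ^3M^2 .
\]
The conditional means of $Y_{l,t}$ differ by at most $\lambda_l\bar e_{l-1,t}$. For $l\le J$ we have $a_l-a_{l-1}=2^{-l}$, $\beta_l\le2$ and $\sigma_l^2\ge2^{-l}\tau$, so $\lambda_l^2\le4h^2J2^{-l}/\tau$. Also $\lambda_{J+1}^2=h^24^{-J}dT/\alpha$. The total is at most
\[
\sum_{l=1}^{J+1}\lambda_l^2\cdot3\cdot2^{l-1}J^3M^2\le\frac{6h^2J^5M^2}{\tau}+\frac{3h^2J^6M^2d}{\alpha}=\frac{9d\,(hJ^3M)^2}{\alpha}.
\]
Finally, $hJ^3M=12hT/n=1200/(n\sqrt\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}(ii)]
Condition on $y_0$ and on the centered Gaussian vectors that initialize the phases. These are independent of the data. By Lemma~\ref{lem:privacy}, all anchors and positions are then functions of the concatenated sequence of the vectors $Y_t$. The levels $\alpha_k$ decrease geometrically and are at least $10^4\sqrt d/(\mu n)$. So the squared distances between the conditional means sum to at most
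\[
\sum_k\Big(\frac{3600\sqrt d}{\alpha_kn}\Big)^2\le\frac{(0.36\mu)^2}{1-0.81}\le\mu^2 .
\]
Apply Lemma~\ref{lem:adaptive}. We used only the bound $\|g_i\|\le1$ and the fact that $g_i$ depends only on user $i$.
\end{proof}

\section{Convergence of the Multiscale Momentum Method}

We measure progress by
\[
U_\alpha(x)=V(x)-V(x^*)+\frac\alpha2\|x\|^2,\qquad\Gamma_\alpha(x)=\ip{g(x)+\nabla\omega(x)}{x-x^*}+\frac\alpha2\|x\|^2,
\]
and by $P_\alpha=\Gamma_\alpha+3U_\alpha$. Convexity gives $\Gamma_\alpha\ge U_\alpha\ge\frac\alpha2\|x\|^2$. All three functions are nondecreasing in $\alpha$.

Fix one phase, with anchor $y$, and drop the subscript $\alpha$. Its potential and energy are
\[
\widetilde U(x)=U(x)+\gamma\big[F(x)-F(y)-\ip{g(y)}{x-y}\big],\qquad\cH(x,\bu)=\widetilde U(x)+\frac12\|\bu\|^2 .
\]
The function $\widetilde U$ is convex, $\widetilde U\ge U$, and $\widetilde U(y)=U(y)$. Let $H=\max_{0\le t\le T}\E\cH(z_t)$. This is finite, because the forces grow at most linearly in $x$.

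\begin{lemma}[Energy bound]\label{lem:energy}
$H\le1.01\,(U(y)+7\alpha)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the probability density proportional to $e^{-\cH/\tau}$. For a random state $z$, define the free energy
\[
\cF(z)=\E\cH(z)-\tau S(z).
\]
It equals $\tau\KL(z\|\pi)$ up to an additive constant. Put $\Delta_i(x)=(1+\gamma)(g_i(x)-g_i(y))$ and $\bar\Delta=\frac1n\sum_i\Delta_i$. Then $m_t+\bar\Delta(x_t)$ is a subgradient of $\widetilde U$ at $x_t$. We split step $t$ into four parts and bound the change of $\cF$ in each. Write $v=v_{t-1}$.

\emph{Moving the position.} The map $(x,\bu)\mapsto(x+hv,\bu)$ preserves volume. By convexity of $\widetilde U$, applied at the \emph{new} position, $\cF$ increases by at most
\begin{equation}\label{eq:part1}
h\,\E\ip{m_t+\bar\Delta(x_t)}{v}.
\end{equation}

\emph{Subtracting $h\theta_jr_t$ from each $u_j$.} First fix the index $i_t=i$. Nothing happens where $\Delta_i(x)=0$. Elsewhere, let $\mathbf e$ be the unit vector in momentum space whose $j$-th block is $\theta_j\Delta_i(x)/(\sqrt2\|\Delta_i(x)\|)$. The number $w$ in \eqref{eq:kick} equals $\ip{\bu}{\mathbf e}/\sqrt\tau$, and the number $c$ depends only on $x$.

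The update leaves $x$ and the component of $\bu$ orthogonal to $\mathbf e$ unchanged. With probability $q$, it replaces $w$ by $w-c\rho(c,w)=\Psi_c(w)$. Under $\pi$, the variable $w$ is standard normal conditionally on the unchanged coordinates. Apply Lemma~\ref{lem:lazy}(b) conditionally on these coordinates, and use the chain rule. Since $\tau qcw=h\ip{\Delta_i(x)}{v}$, the free energy increases by at most $-h\,\E\ip{\Delta_i(x_t)}{v}+2\tau q^2$.

The index $i_t$ is independent of the state. By convexity of the divergence, the increase for a uniformly random index is at most
\begin{equation}\label{eq:part2}
-h\,\E\ip{\bar\Delta(x_t)}{v}+2\tau q^2 .
\end{equation}

\emph{Subtracting $h\theta_jm_t$ from each $u_j$.} Since $m_t$ is a function of $x_t$, this map preserves volume. The velocity before it is $v-2hr_t$, so the kinetic energy changes by $-h\ip{m_t}{v-2hr_t}+h^2\|m_t\|^2$. By \eqref{eq:rt}, $\E[\|r_t\|\mid x_t]\le5/2$. Also $\|m_t\|\le1+n^9+\alpha\|x_t\|$, and $\alpha\,\E\|x_t\|^2\le2H$. So the increase is at most
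\begin{equation}\label{eq:part3}
-h\,\E\ip{m_t}{v}+h^2\,\E(\|m_t\|+3)^2\le-h\,\E\ip{m_t}{v}+h^2(3n^{18}+4H).
\end{equation}

\emph{Damping and noise.} For $j\le J$, the kernel $u_j\mapsto a_ju_j+\sigma_j\xi_{j,t}$ preserves $\cN(0,\tau I)$. Hence it preserves $\pi$ and does not increase $\cF$. The noise added to $u_{J+1}$ does not decrease the entropy, and it raises the mean energy by $d\sigma_{J+1}^2/2=\alpha/(2T)$.

The terms of first order in $h$ in \eqref{eq:part1}--\eqref{eq:part3} cancel. We have $2q^2T\le\frac12$ and $\tau\le\alpha$. Also $h^2T=10^4/(T\alpha)$, where $T\ge n^{20}$ and $\alpha\ge10^4/n$. Summing over the steps, we get for every $t\le T$
\begin{equation}\label{eq:free}
\cF(z_t)\le\cF(z_0)+2\tau q^2T+h^2T(3n^{18}+4H)+\frac\alpha2\le\cF(z_0)+2\alpha+\frac{H}{1000}.
\end{equation}

It remains to bound the entropy and the initial energy. Use $S(z_t)\le-\E\log p(z_t)$ with the Gaussian density $p\propto\exp(-(\alpha\|x\|^2+\|\bu\|^2)/(400\tau))$. Since $\cH\ge\frac12(\alpha\|x\|^2+\|\bu\|^2)$ and $\tau\le\alpha$,
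\begin{align*}
S(z_t)&\le\frac{H}{200\tau}+\frac d2\log(400\pi)+\frac{(J+1)d}{2}\log(400\pi\tau),\\
S(z_0)&\ge\frac d2\log(2\pi4^{-J})+\frac{(J+1)d}{2}\log(2\pi\tau),
\end{align*}
where $\pi$ in these two lines is the usual constant. Hence
\[
\tau\big(S(z_t)-S(z_0)\big)\le\frac H{200}+\frac{\tau d}2\big((J+2)\log200+J\log4\big)\le\frac H{200}+4\alpha .
\]
The function $\widetilde U-\frac\alpha2\|\cdot\|^2$ is $(n^9+2)$-Lipschitz, so
\[
\E\cH(z_0)\le U(y)+(n^9+2)2^{-J}\sqrt d+\frac\alpha2d4^{-J}+\frac{(J+1)d\tau}2\le U(y)+\alpha .
\]
Combining these two bounds with \eqref{eq:free} gives $H\le U(y)+7\alpha+0.006H$.
\end{proof}

\begin{lemma}[Progress in one phase]\label{lem:progress}
$\E P(x_{t^*})\le0.8\,P(y)+23\alpha$.
\end{lemma}

\begin{proof}
We first show that the force is correlated with $x_t-x^*$. Let
\[
A_i(x)=\ip{g_i(x)-g_i(y)}{x-x^*},\qquad B_i=f_i(x^*)-f_i(y)-\ip{g_i(y)}{x^*-y}\ge0 .
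\]
By convexity, $\ip{g_i(x)}{x-x^*}\ge f_i(x)-f_i(x^*)$ and $\ip{g_i(y)}{x-y}\le f_i(x)-f_i(y)$. Together these give $A_i(x)\ge-B_i$. Hence $\lambda A_i(x)\ge A_i(x)-2\gamma B_i$ for all $\lambda\in[1,1+2\gamma]$.

Adding the nonnegative quantity $\omega(x^*)-\omega(y)-\ip{\nabla\omega(y)}{x^*-y}$ to the average of the $B_i$ shows that $\frac1n\sum_iB_i\le\Gamma(y)-U(y)\le\Gamma(y)$. By \eqref{eq:rt} and the inequality $\ip{x}{x-x^*}\ge\frac12\|x\|^2-\frac12$,
\begin{align}
\E[\ip{b_t}{x_t-x^*}\mid z_{t-1}]&\ge\ip{g(x_t)+\nabla\omega(x_t)+\alpha x_t}{x_t-x^*}-2\gamma\Gamma(y)\notag\\
&\ge\Gamma(x_t)-\frac\alpha2-2\gamma\Gamma(y).\label{eq:corr}
\end{align}

Next we use the undamped momentum $p_t=u_{J+1,t}=p_{t-1}-hb_t+\sigma_{J+1}\xi_{J+1,t}$. It satisfies
\[
\E\ip{p_t}{x_t-x^*}-\E\ip{p_{t-1}}{x_{t-1}-x^*}=h\,\E\ip{p_{t-1}}{v_{t-1}}-h\,\E\ip{b_t}{x_t-x^*}.
\]
Sum over $t$ and divide by $hT=100/\sqrt\alpha$. Since $\E\ip{p_0}{x_0-x^*}=0$,
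\begin{equation}\label{eq:virial}
\frac1T\sum_{t=1}^T\E\ip{b_t}{x_t-x^*}=\frac1T\sum_{t=0}^{T-1}\E\ip{p_t}{v_t}-\frac{\sqrt\alpha}{100}\,\E\ip{p_T}{x_T-x^*}.
\end{equation}
We have $\ip{p_t}{v_t}\le\sqrt2\|\bu_t\|^2\le3(\cH(z_t)-U(x_t))$, and the last expression is nonnegative. So the first term on the right of \eqref{eq:virial} is at most $3(H-\E U(x_{t^*}))+3H/T$. Also
\[
\sqrt\alpha\,\|p_T\|(\|x_T\|+1)\le\|p_T\|^2+\frac\alpha2\|x_T\|^2+\frac\alpha2\le2\cH(z_T)+\frac\alpha2 ,
\]
so the second term is at most $H/50+\alpha/200$. With \eqref{eq:corr} and Lemma~\ref{lem:energy}, we get
\[
\E\big[\Gamma(x_{t^*})+3U(x_{t^*})\big]\le3.03H+\alpha+2\gamma\Gamma(y)\le3.1\,U(y)+0.1\,\Gamma(y)+23\alpha .
\]
Finally, $3.1U+0.1\Gamma\le2.4U+0.8\Gamma=0.8P$, because $U\le\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}(iii)]
We show by induction that $\E P_{\alpha_k}(y_k)\le230\alpha_k$. Since $\nabla\omega(y_0)=0$, we have $P_1(y_0)\le4\Gamma_1(y_0)\le10$. By monotonicity in $\alpha$ and Lemma~\ref{lem:progress},
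\[
\E P_{\alpha_{k+1}}(y_{k+1})\le0.8\cdot230\alpha_k+23\alpha_k=230\alpha_{k+1}.
\]
As $U\le P/4$, it follows that $\E U_{\alpha_k}(y_k)\le58\alpha_k$. The method stops at the first $k$ with $\alpha_k<10^4\sqrt d/(\mu n)$, which gives the bound for $y_{\mathrm{out}}$. By Lemma~\ref{lem:energy}, every position has expected suboptimality at most $1.01(58+7)\le66$.
\end{proof}

\section{DP Convex Optimization}\label{sec:dp}

We now prove Theorems~\ref{thm:main} and~\ref{thm:gen}.

\subsection{DP-ERM}

\begin{theorem}[DP-ERM]\label{thm:erm}
For every $0<\mu\le1$ there is a $\mu$-GDP algorithm with excess empirical risk $O(GD\sqrt d/(\mu n))$ that makes $O(n\log^5n)$ subgradient queries, all in $\cK$. The same holds with $O(nd\log^5n)$ value queries in $\cK$.
\end{theorem}

\begin{proof}
Scale so that $G=D=1$, and restrict to the affine hull of $\cK$. If $\cK$ is a single point, or if $\mu n<10^4\sqrt d$, any fixed point of $\cK$ meets the bound. So assume neither is the case.

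\emph{Rounding the domain.} By John's theorem, after a translation we have $\mathcal E\subseteq\cK\subseteq d\mathcal E$ for an ellipsoid $\mathcal E$ centered at $0$. Stretch every semi-axis of $\mathcal E$ that is shorter than $1/d$ to length $1/d$. The inverse of this linear map is a contraction, so the losses remain $1$-Lipschitz.

The new domain contains $B(0,1/d)$. The component of any of its points along the stretched axes has norm at most $1$, and so does the remaining component. After halving the domain and the losses, which costs a factor $2$ in the risk, we may assume that the losses are $1$-Lipschitz and
\[
B(0,\tfrac1{2d})\subseteq\cK\subseteq B(0,1).
\]

\emph{The algorithm.} Let $\cK'=(1-\frac1n)\cK$ and $r=\frac1{4dn}$, so that $\cK'+B(0,2r)\subseteq\cK$. Let $f_i$ be the Lipschitz extension of $f(\cdot;s_i)$. Let $g_i$ be the oracle's answer in the interior of $\cK$, and a fixed measurable subgradient selection of $f_i$ elsewhere. Take $\omega=n^9\dist(\cdot,\cK')$, and draw $y_0$ uniformly from $B(0,\frac1{4d})\subseteq\cK'$. If $\Pi$ is the projection onto $\cK'$, then
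\begin{equation}\label{eq:penalty}
V(x)\ge F(\Pi x)+(n^9-1)\dist(x,\cK').
\end{equation}
So $V$ is minimized in $\cK'$, and we have an instance of Problem~\ref{prob:core}.

Run the method of Section~\ref{sec:method} and return $\Pi y_{\mathrm{out}}$, with two exceptions. If the schedule is not good, abort and return $0$. Do the same if the method is about to query a point at distance more than $r$ from $\cK'$. All queries then lie in the interior of $\cK$, and there are at most $3nJ^5$ of them.

\emph{Privacy.} The output is a function of the schedule and of the anchors and positions of the run that never aborts. It is constant when the schedule is not good. By Theorem~\ref{thm:core}(ii), the algorithm is $\mu$-GDP.

\emph{Risk.} In the run that never aborts, Theorem~\ref{thm:core}(iii) and \eqref{eq:penalty} show that each anchor and each position is farther than $r$ from $\cK'$ with probability at most $66/((n^9-1)r)$. The variable $I_t$ is independent of $x_t$. So the probability of a query at such a point is at most
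\[
J(1+qT)\cdot\frac{66\cdot4dn}{n^9-1}\le\frac{528\,n^6d}{n^9-1}\le\frac1n .
\]
An abort therefore adds $O(1/n)$ to the risk. Also $\min_{\cK'}F\le\min_\cK F+1/n$. By \eqref{eq:penalty} and Theorem~\ref{thm:core}(iii), the excess empirical risk is $O(\sqrt d/(\mu n))$.

\emph{Value queries.} As in \cite{LSV18}, we use finite differences at random points. For $0<\iota\le r$, let $\widehat g_i(x)$ be the vector of forward differences of $f_i$ at $x$ with step $\iota$ in the $d$ coordinate directions, projected onto $B(0,1)$. Run the same algorithm with $\widehat g_i$ in place of $g_i$. Each evaluation costs $d+1$ value queries in $\cK$. Theorem~\ref{thm:core}(ii) still gives privacy. We show that, for small enough $\iota$, the two algorithms are within total variation distance $1/n$ on every dataset. Below, $C$ denotes finite constants that depend only on $n,d,\mu$.

For a convex $1$-Lipschitz function $\psi$ on $\R$, the function $(\psi(t+\iota)-\psi(t))/\iota-\psi'(t)$ is nonnegative. Its integral is $\frac\iota2(\psi'(\infty)-\psi'(-\infty))\le\iota$. Applying this along each coordinate gives
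\[
\int_\cK\|\widehat g_i-g_i\|\le d2^d\iota .
\]
In the run with exact subgradients, $y_0$ and every $x_t$ have densities at most $C$. Indeed, $x_t$ is the sum of an independent nondegenerate Gaussian vector and another vector. The same density bound holds for the later anchors. So, along that run and up to an abort, the error of $\widehat g_i$ at each queried point has mean at most $C\iota$.

The velocities have second moments at most $C$, and $R$ is uniformly continuous on compact sets. Let $\widehat b_t$ be the force computed from the $\widehat g_i$ along the exact run. It follows that $\widehat b_t-b_t\to0$ in probability as $\iota\to0$, uniformly over the datasets.

Given a common schedule and a common past, the next momenta in the two runs are Gaussian with the same nondegenerate covariance. Their means are at distance at most $C\|\widehat b_t-b_t\|$. Coupling the runs one step at a time, their total variation distance is at most $\sum\E\min\{1,C\|\widehat b_t-b_t\|\}$, where the sum is over the at most $JT$ steps before an abort. This is at most $1/n$ for some $\iota$ depending only on $n,d,\mu$. The risk then changes by $O(1/n)$.
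\end{proof}

When the losses are defined everywhere, the steps without queries need not be carried out one at a time.

\begin{theorem}[DP-ERM Implementation]\label{thm:time}
Suppose the losses are convex and $G$-Lipschitz on $\R^d$, and subgradients may be queried anywhere. Then the privacy and risk guarantees of Theorem~\ref{thm:erm} can be achieved with $O(n\log^5n)$ subgradient queries, projections onto $\cK$ and evaluations of the scalar function $\rho$, together with $nd\log^{O(1)}n$ arithmetic operations and scalar random draws.
\end{theorem}

\begin{proof}
Assume $G=D=1$, $0\in\cK$ and $\mu n\ge10^4\sqrt d$. Apply Theorem~\ref{thm:core} with $f_i=\frac12(f(\cdot;s_i)+\dist(\cdot,\cK))$, $\omega=0$ and $y_0=0$. Return the projection $\Pi_\cK y_{\mathrm{out}}$, or $0$ if the schedule is not good. We have $2V(x)\ge F(\Pi_\cK x;\cD)$, with equality on $\cK$. This gives the risk bound, and privacy follows as before.

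To draw the schedule, generate only the steps with $I_t=1$. The gaps between them are geometric. Stop as soon as the schedule is seen not to be good.

At every other step, $b_t=g(y)+\alpha x_t$. So between two queries, each of the $d$ coordinates follows an affine recursion with Gaussian noise in dimension $J+2$, and the matrices of this recursion are the same for all coordinates. The linear part, the response to $g(y)$ and the noise covariance of a stretch of at most $T$ steps can be computed by repeated squaring in $J^{O(1)}$ operations. The state at the next query, or at time $t^*$, can then be sampled exactly in $dJ^{O(1)}$ operations.
\end{proof}

\subsection{DP-SCO and Generalization Error}

Integrating the definition of privacy over level sets shows the following. If $\cA$ is $(\eps,\delta)$-DP, $\cD$ and $\cD'$ are neighbors, and $0\le\ell\le B$, then
\begin{equation}\label{eq:mult}
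\E\,\ell(\cA(\cD))\le e^\eps\,\E\,\ell(\cA(\cD'))+\delta B .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Let $x^*$ minimize $\HF$ over $\cK$. Take $g_s$ as in \eqref{eq:firstorder}, and let $\bar g=\E_sg_s$. For $x\in\cK$, define
\[
\ell(x;s)=\big[f(x;s)-f(x^*;s)-\ip{g_s}{x-x^*}\big]+\ip{\bar g}{x-x^*}.
\]
Both terms are nonnegative, so $0\le\ell\le3GD$. Moreover $\E_s\ell(x;s)=\HF(x)-\HF(x^*)$.

Draw a fresh sample $s'$, and let $\cD^{(i)}$ be $\cD$ with $s_i$ replaced by $s'$. By \eqref{eq:mult}, and then by exchanging $s_i$ with $s'$,
\[
\E\,\ell(\cA(\cD);s')\le e^\eps\,\E\,\ell(\cA(\cD^{(i)});s')+3\delta GD=e^\eps\,\E\,\ell(\cA(\cD);s_i)+3\delta GD .
\]
The left side is the excess population loss. Now average over $i$. For every $x\in\cK$,
\begin{equation}\label{eq:emp}
\frac1n\sum_i\ell(x;s_i)\le F(x;\cD)-\min_\cK F(\cdot;\cD)+D\Big\|\frac1n\sum_ig_{s_i}-\bar g\Big\| .
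\end{equation}
The last norm has expectation at most $G/\sqrt n$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:erm} with $\mu$ as in \eqref{eq:mu}, and then apply Theorem~\ref{thm:gen}.
\end{proof}

\section{Optimality of the Query Complexity}\label{sec:opt}

In this section $G=D=1$, $\eps\le1$ and $\delta\le\min\{\frac1{10},n^{-1/2}\}$.

\subsection{Subgradient Queries}

If $\eps$ is small or a larger error is acceptable, we can run the algorithm on a subsample.

\begin{corollary}\label{cor:all}
For every $\alpha\in[\alpha^*,1]$ there is an $(\eps,\delta)$-DP algorithm with excess empirical risk $O(\alpha)$ and excess population loss $O(\alpha+n^{-1/2})$ that makes
\[
O\Big(\Big(\frac{\sqrt{d\log(1/\delta)}}{\alpha}+\min\Big\{n,\frac1{\alpha^2}\Big\}\Big)\log^5n\Big)
\]
subgradient queries.
\end{corollary}

\begin{proof}
Let $m=\lceil\sqrt{d\log(1/\delta)}/\alpha+\alpha^{-2}\rceil$. If $m\ge n$, use Theorem~\ref{thm:main}. Otherwise draw an ordered sample $\mathcal S$ of $m$ users without replacement. Run the algorithm $\cA$ of Theorem~\ref{thm:main} on $\mathcal S$, with parameters $\eps_0=\min\{1,\eps n/(2m)\}$ and $\delta$.

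Sampling without replacement turns $(\eps_0,\delta)$-DP into $(\log(1+\frac mn(e^{\eps_0}-1)),\frac mn\delta)$-DP \cite{BBG18}. So the result is $(\eps,\delta)$-DP. Its excess empirical risk on $\mathcal S$ is $O(\sqrt{d\log(1/\delta)}/(\eps_0m))=O(\alpha)$.

To pass from $\mathcal S$ to $\cD$, define $\ell$ as in the proof of Theorem~\ref{thm:gen}, for the uniform distribution on $\cD$. Fix $i$. If $i\notin\mathcal S$, replace a uniformly random entry of $\mathcal S$ by $i$. This couples $\mathcal S$ with a neighboring or equal sample that has the law of $\mathcal S$ given $i\in\mathcal S$. By \eqref{eq:mult},
\[
\frac1n\sum_i\E\,\ell(\cA(\mathcal S);s_i)\le\frac en\sum_i\E\big[\ell(\cA(\mathcal S);s_i)\mid i\in\mathcal S\big]+3\delta=e\,\E\Big[\frac1m\sum_{i\in\mathcal S}\ell(\cA(\mathcal S);s_i)\Big]+3\delta .
\]
The left side is the excess empirical risk on $\cD$. By \eqref{eq:emp} applied to $\mathcal S$, the right side is $O(\alpha+m^{-1/2}+\delta)=O(\alpha)$. The bound on the population loss follows from Theorem~\ref{thm:gen}.
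\end{proof}

Menart and Nikolov \cite{MN26} show that a private algorithm with excess empirical risk $\alpha$ needs $\widetilde\Omega(\sqrt d/\alpha+\min\{n,\alpha^{-2}\})$ first-order queries. This bound makes no assumption on how the algorithm uses the gradients, and it holds even for smooth losses. In the range of parameters that their theorem covers, Corollary~\ref{cor:all} matches it up to factors logarithmic in $n$ and $1/\delta$.

\subsection{Value Queries}

By \cite[Theorem 7.1 and the proof of Corollary 7.6]{GLL22}, an algorithm that makes $k$ value queries has excess population loss $\widetilde\Omega(\min\{1,\sqrt{d/k}\})$ on some distribution of Lipschitz linear losses over a ball. By Theorem~\ref{thm:gen}, a private algorithm with excess empirical risk $O(\alpha^*)$ has excess population loss $O(\alpha^*+n^{-1/2})$. So the lower bound applies to DP-ERM as well. Whenever $\alpha^*+n^{-1/2}$ is below the trivial error by a sufficiently large logarithmic factor, DP-ERM needs
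\[
\widetilde\Omega\Big(\frac{d}{(\alpha^*+n^{-1/2})^2}\Big)=\widetilde\Omega\Big(\min\Big\{\frac{\eps^2n^2}{\log(1/\delta)},\,nd\Big\}\Big)
\]
value queries. The sampler of \cite{GLL22} attains the first term of the minimum, in expectation, and Theorem~\ref{thm:main} attains the second. In both cases the same output is also optimal for DP-SCO.

\end{document}
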